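\documentclass[10pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\title{The Growth of the Shadiness Constants of Finite-Dimensional Normed Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\setsep}{\;;\;}
\newcommand{\name}[1]{\textsc{#1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
  The shadiness constant $s_k(d)$ is the least number such that every
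  $d$-dimensional normed space has a rank-$k$ projection of at most
  this norm. \name{Gluskin}'s random spaces show that it is at least a
  power of $d$ when $d^{1/2+\eps}\leq k \leq d/2$. On the other hand,
  \name{Szarek} and \name{Tomczak-Jaegermann} found in every space a
  projection of polylogarithmic norm and rank about
  $\exp\sqrt{\log d}$. We close the gap between these results: for
  $k=d^\alpha \leq d/2$ we prove $s_k(d)=d^{\Theta(\alpha^2)}$ up to
  polylogarithmic factors, uniformly in $\alpha$. In particular, for
  every $\alpha>0$ there are spaces in which all projections of rank
  and corank at least $d^\alpha$ have norm at least a power of $d$.

  The spaces are explicit, and every operator on them is close to a
  multiple of the identity somewhere on each subspace of dimension
  $d^\alpha$. The same construction shows that among quotients of
  subspaces of $L_q$, $q>2$, the exact exponent of the rank at which
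  well-bounded projections can disappear is $2/q$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Suppose that a sculptor works in a very large number of dimensions and
is paid for shade. She delivers a centrally symmetric convex stone.
Her client then lays a floor through its center, chooses the direction
of the light, and pays according to how far the shadow reaches beyond
the stone. If the floor is a line, the client can always avoid paying.
If the floor has half of all dimensions, the sculptor does very well
by carving at random. But once the dimension of the floor drops below
the square root of the dimension of the stone, the familiar random
stones are of no use to her. We will give her a design which keeps
working far below this point, and we will determine the order of the
exponent in the best income she can guarantee.

To make this precise, let $\nu$ be a norm on $\bbR^d$ and write
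$\nu(T)$ for the corresponding operator norm of a matrix $T$.
Following \name{Epperlein} \cite{Epp25}, we consider the
\emph{shadiness constants}
\begin{align*}
  s_k(\nu)&:=\inf\{\nu(P) \setsep P \text{ is a projection of rank } k\},\\
  s_k(d)&:=\sup\{s_k(\nu) \setsep \nu \text{ is a norm on } \bbR^d\}.
\end{align*}
Passing from $P$ to $I-P$ shows that $s_k$ and $s_{d-k}$ differ by at
most one. For questions of growth we may thus assume $k\leq d/2$.

The problem of estimating these quantities has two sources.
\name{Bosznay} and \name{Garay} \cite{BG86} proved that a generic norm
satisfies $s_k(\nu)>1$ for $2\leq k\leq d-1$, and asked for
quantitative bounds. \name{Epperlein} \cite{Epp25} obtained
$s_2(3)\geq 1.01$, motivated by work with \name{Wirth} on the joint
spectral radius \cite{EW25}. \name{Kobos} \cite{Kob26} recently proved
that $s_{d-k}(d)\geq c_k>1$ for all $d\geq k+2$.

The second source is the local theory of Banach spaces. The theorem of
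\name{Kadec} and \name{Snobar} \cite{KS71} gives $s_k(d)\leq\sqrt{k}$,
and \name{Pisier} \cite{Pis83} constructed an infinite-dimensional
space in which every projection of rank $k$ has norm at least
$c\sqrt{k}$. In finite dimensions \name{Gluskin} \cite{Glu81} showed
that
\begin{equation}
  \label{eq:gluskin}
  s_k(d)\geq \frac{ck}{\sqrt{d\log d}}, \qquad k \leq d/2,
\end{equation}
and \name{Szarek} \cite{Sza83} obtained the order $\sqrt{d}$ for ranks
proportional to $d$. Both use random spaces. The bound
\eqref{eq:gluskin} is void for $k\leq\sqrt{d}$, and \name{Mankiewicz}
and \name{Szarek} \cite{MS94} showed that this reflects an actual
limitation of the method.

In the opposite direction, \name{Szarek} and
\name{Tomczak-Jaegermann} \cite{ST09} proved that every
$d$-dimensional space has a projection of polylogarithmic norm whose
rank is roughly $\exp\sqrt{\log d}$. Its range is close to $\ell_1$,
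$\ell_2$ or $\ell_\infty$ of that dimension. They observed that for
\emph{such ranges} the rank cannot be pushed beyond
$\exp(C\sqrt{\log d\,\log\log d})$. Their examples are the spaces
$\ell_q^d$, which have norm-one projections of every rank, and so give
no information on $s_k(d)$. As they point out, the known results were
compatible with every space splitting into well-complemented summands
of any prescribed dimension below $\sqrt d$.

Our main result determines the behavior of $s_k(d)$ between
$\exp\sqrt{\log d}$ and $\sqrt{d}$, and beyond. Throughout the paper
we put
\[ n:=\lceil \log_2 d\rceil. \]

\begin{theorem}
  \label{thm:main}
  There is an absolute constant $C$ such that for all integers
  $2\leq k\leq d/2$, writing $k=d^\alpha$, we have
  \[
    \frac{d^{\alpha^2/1600}}{4n^{14}}\;\leq\; s_k(d)\;\leq\; C\,n\,d^{32\alpha^2}.
  \]
  Moreover, there is a single norm on $\bbR^d$ for which the lower bound
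  holds for all projections of rank between $k$ and $d-k$.
\end{theorem}

Thus the square root in \eqref{eq:gluskin} is not a threshold for
general normed spaces. Since $d^{\alpha^2}=\exp(\log^2k/\log d)$, we
can read off where the thresholds really are.

\begin{corollary}
  \label{cor:thresholds}
  Let $2\leq k=k(d)\leq d/2$ and let $d\to\infty$.
  \begin{enumerate}[(a)]
  \item We have $s_k(d)\leq(\log d)^{O(1)}$ if and only if
    $\log k=O(\sqrt{\log d\,\log\log d})$.
  \item We have $s_k(d)=d^{o(1)}$ if and only if $k=d^{o(1)}$.
  \end{enumerate}
\end{corollary}

In other words, the restriction on the rank found in \cite{ST09} for
three special ranges holds for all projections.

The upper bound in Theorem~\ref{thm:main} comes from running the
argument of \cite{ST09} with other parameters. The new part is the
lower bound. It follows from a statement about all operators, on spaces
which are uniformly convex and uniformly smooth.

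\begin{theorem}
  \label{thm:operators}
  Let $d\geq3$, $2<q<\infty$ and $0<\eps\leq 1-2/q$. There is a norm
  $\nu$ on $\bbR^d$ such that $(\bbR^d,\nu)$ is isometric to a quotient
  of a subspace of $L_q$ and has the following properties.
  \begin{enumerate}[(a)]
  \item For every $T\in\bbR^{d\times d}$ there is $\lambda\in\bbR$
    such that every subspace of dimension at least $d^{2/q+\eps}$
    contains a vector $x\neq0$ with
    \[ \nu(Tx-\lambda x)\leq 2n^{14}d^{-\eps^2/400}\,\nu(T)\,\nu(x). \]
  \item Every projection $P$ whose rank and corank are at least
    $d^{2/q+\eps}$ satisfies $\nu(P)\geq d^{\eps^2/400}/(4n^{14})$.
  \end{enumerate}
\end{theorem}

The exponent $2/q$ is optimal for every $q$. Indeed, quotients of
subspaces of $L_q$ have type $2$ and cotype $q$ with constants
depending only on $q$. By \name{Figiel}, \name{Lindenstrauss} and
\name{Milman} \cite{FLM77}, a $d$-dimensional space of this kind has
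subspaces $2$-isomorphic to $\ell_2^k$ for all $k\leq c_qd^{2/q}$. By
\name{Maurey}'s extension theorem \cite{Mau74}, these are ranges of
projections of norm at most $C_q$. Theorem~\ref{thm:operators} says
that there need not be any well-complemented subspace which is larger
by a power of $d$, apart from those of small codimension.

We have not optimized the numerical constants, and we do not determine
the exact coefficient of $\alpha^2$. Because of the powers of $n$, our
lower bounds say nothing when $k\leq\exp\sqrt{\log d}$, and in
particular nothing about fixed $k$.

Let us describe the construction. We start from $\ell_p^d$, with $p$
somewhat smaller than $q$. A flat vector with about $2^j$ non-zero
coordinates is measured after applying a matrix $A_j$, which changes
slowly and periodically with $j$. In the course of one period, $A_j$
shrinks in turn each eigenspace of five fixed involutions. A subspace
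of dimension well above $d^{2/p}$ contains many almost disjoint
vectors, and by adding up a suitable number of them we can move to any
point of the period. An operator of small norm must therefore almost
commute with all five involutions when tested on such vectors. Short
words in these involutions average every matrix to a multiple of the
identity.

Several ingredients have well-known ancestors. The building blocks of
the norm are the $K$-functionals of real interpolation \cite{BL76}.
Imposing several competing norms on small blocks in order to restrict
the bounded operators is an idea used, for example, by
\name{Komorowski} and \name{Tomczak-Jaegermann} \cite{KT95}. Part~(a)
of Theorem~\ref{thm:operators} is a finite-dimensional counterpart of
the ``scalar plus strictly singular'' property of \name{Gowers} and
\name{Maurey} \cite{GM93}. For random subspaces of $\ell_\infty^N$,
statements in the same spirit appear in \cite{MS94}.

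Section~\ref{sec:notation} fixes notation and provides the five
involutions. The norm is defined in Section~\ref{sec:norm}, and the
test vectors are introduced in Section~\ref{sec:spread}. We prove
Theorem~\ref{thm:operators} in Section~\ref{sec:operators}. The upper
bound, and with it Theorem~\ref{thm:main}, is proved in
Section~\ref{sec:upper}.

\section{Notation and Preliminaries}
\label{sec:notation}

All spaces are real. We index the coordinates of $\bbR^d$ by
$b\in\{0,\dots,d-1\}$, which we identify with $\bbZ/d\bbZ$. The
coordinates of $x$ are $x(b)$, the standard basis vectors are $e_b$,
and $\norm{\cdot}_r$ is the $\ell_r$-norm. The dual norm of $\nu$ is
$\nu^*(y)=\max\{y^\top x \setsep \nu(x)\leq1\}$. Except in
Section~\ref{sec:upper}, random vectors take finitely many values.

Let $\calD$ be the convex hull of the signed permutation matrices. This
set is closed under products, transposition and multiplication by
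scalars in $[-1,1]$. Its elements are contractions for every norm which
is invariant under signed permutations. If $U$ is a signed permutation
matrix with $U^2=I$, then $\Pi=\frac12(I\pm U)$ is an orthogonal
projection, and
\begin{equation}
  \label{eq:two-eigenvalues}
  a\Pi+a'(I-\Pi)=\tfrac{a+a'}{2}I\pm\tfrac{a-a'}{2}U\in\calD
  \qquad\text{for } a,a'\in[-1,1].
\end{equation}

For an integer $j\geq0$ we define the norm
\[ J_j(x):=\max\{\norm{x}_\infty,\,2^{-j}\norm{x}_1\}. \]
The elements of $\calD$ are contractions for $J_j$, and
\begin{equation}
  \label{eq:holder}
  \norm{x}_r\leq\norm{x}_\infty^{1-1/r}\norm{x}_1^{1/r}\leq 2^{j/r}J_j(x)
  \qquad\text{for } 1\leq r<\infty.
\end{equation}

The next two lemmas are standard.

\begin{lemma}
  \label{lem:dyadic}
  Let $d\geq3$ be odd, $1\leq r<\infty$ and $\norm{x}_r\leq1$. Then
  $x=\sum_{u=0}^{n-1}2^{-u/r}x_u$, where $J_u(x_u)\leq1$ and
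  $\abs{x_u(b)}\leq d^{1/r}\abs{x(b)}$ for all $u$ and $b$.
\end{lemma}
\begin{proof}
  Note that $2^{n-1}<d<2^n$. Order the coordinates of $x$ by decreasing
  absolute value. The one in position $i$ has absolute value at most
  $i^{-1/r}$. Let $x_u$ be $2^{u/r}$ times the restriction of $x$ to the
  positions $2^u\leq i<2^{u+1}$. This vector has at most $2^u$ non-zero
  coordinates, all of absolute value at most one.
\end{proof}

\begin{lemma}
  \label{lem:john}
  Let $E$ be a $k$-dimensional normed space. There is a random vector
  $x$ in the unit sphere of $E$ such that $\bbE f(x)^2\leq1/k$ for every
  linear functional $f$ of norm at most one.
\end{lemma}
\begin{proof}
  Give $E$ the inner product whose unit ball is the ellipsoid of maximal
  volume in the unit ball of $E$. Then $f$ has Euclidean norm at most
  one. By \name{John}'s theorem, see \cite{Bal97}, there are finitely
  many vectors $x_i$, of length one in both norms, and weights $c_i>0$
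  such that $\sum_ic_ix_i\otimes x_i$ is the identity. Hence
  $\sum_ic_i=k$ and $\sum_ic_if(x_i)^2\leq1$. Let $x=x_i$ with
  probability $c_i/k$.
\end{proof}

We now choose the involutions on which the construction is based.

\begin{lemma}
  \label{lem:involutions}
  Let $d\geq3$ be odd. There are signed permutation matrices
  $U_1,\dots,U_5$ with $U_i^2=I$, and a random matrix $W$ whose values
  are products of at most $11n$ factors from $\{U_1,\dots,U_5\}$, such
  that
  \[ \bbE\,WTW^{-1}=\frac{\tr T}{d}\,I \qquad\text{for all } T\in\bbR^{d\times d}. \]
\end{lemma}
\begin{proof}
  Define permutation matrices by $Re_b=e_{b+1}$ and $Me_b=e_{2b}$. Let
  $Z$ be the diagonal matrix with $Ze_b=e_b$ for $0\leq b<d/2$ and
  $Ze_b=-e_b$ otherwise. Every permutation is a product of two
  permutations whose square is the identity, since every cycle is a
  product of two reflections. So we can write $R=U_1U_2$ and
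  $M=U_3U_4$, and we put $U_5=Z$.

  The matrix $M^{-i}ZM^i$ is diagonal, and its entry at $b$ records the
  $(i+1)$-st binary digit of $b/d$. Since $1/d>2^{-n}$, any two distinct
  coordinates get different signs for some $0\leq i<n$. For
  $\omega\in\{0,1\}^n$ let
  \[
    Z_\omega:=\prod_{i=0}^{n-1}M^{-i}Z^{\omega_i}M^i
    =Z^{\omega_0}M^{-1}Z^{\omega_1}\cdots M^{-1}Z^{\omega_{n-1}}M^{n-1}.
  \]
  This is a product of at most $5n$ of our involutions. The average of
  $Z_\omega TZ_\omega^{-1}$ over $\omega$ is the diagonal part of $T$.

  Next, $MRM^{-1}=R^2$. So if $0\leq a<d$ has the binary expansion
  $a=\sum_{i<n}a_i2^i$, then
  \[ R^a=R^{a_0}MR^{a_1}\cdots MR^{a_{n-1}}M^{-(n-1)} \]
  is a product of at most $6n$ of our involutions. Averaging the
  conjugates of a diagonal matrix by the powers $R^a$ replaces each
  diagonal entry by their mean. Hence $W=R^aZ_\omega$, with $a$ and
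  $\omega$ independent and uniformly distributed, is as required.
\end{proof}

\section{A Norm That Changes with the Scale}
\label{sec:norm}

From here until the end of the proof of
Proposition~\ref{prop:almost-scalar} we fix an odd dimension $d$, real
numbers $q>2$ and $\beta>0$, and an integer $h\geq1$, subject to
\begin{equation}
  \label{eq:conditions}
  \frac1q+2\beta\leq\frac12, \qquad 24h\leq n.
\end{equation}
In particular $n\geq24$. We put
\[
  \theta:=\frac1q+\beta,\qquad p:=\frac1\theta,\qquad
  K:=2^{\beta h},\qquad m:=2^{24h}.
\]

Let $\Pi_1,\dots,\Pi_{10}$ be the projections $\frac12(I\pm U_i)$,
where $U_1,\dots,U_5$ come from Lemma~\ref{lem:involutions}. Put
$c_i:=(2i-1)h$. For integers $0\leq j\leq24h$ define
\[
  A_j:=\begin{cases}
    (I-\Pi_i)+2^{-\beta(h-\abs{j-c_i})}\,\Pi_i
    &\text{if } \abs{j-c_i}\leq h,\ 1\leq i\leq10,\\
    2^{-\beta(2h-\abs{j-22h})}\,I
    &\text{if } \abs{j-22h}\leq2h.
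  \end{cases}
\]
At the endpoints of each of these eleven intervals the formula gives
$I$. So the definition is consistent, and we extend it to all
$j\in\bbZ$ with period $24h$. The matrices $A_j$ are symmetric and
invertible.

\begin{lemma}
  \label{lem:path}
  For all $j,l\in\bbZ$ the following statements hold.
  \begin{enumerate}[(a)]
  \item $A_j\in\calD$.
  \item $2^{-\beta\abs{j-l}}A_jA_l^{-1}\in\calD$.
  \item If $j$ has distance at least $h$ from $22h+24h\bbZ$, then
    $K^{-1}A_j^{-1}\in\calD$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Parts (a) and (c) follow from \eqref{eq:two-eigenvalues}. If
  $\abs{j-l}=1$, then up to a period $j$ and $l$ lie in the same one of
  the eleven intervals. Hence $A_jA_l^{-1}$ equals
  $(I-\Pi_i)+2^{\pm\beta}\Pi_i$ or $2^{\pm\beta}I$, and (b) again follows
  from \eqref{eq:two-eigenvalues}. In general, $A_jA_l^{-1}$ is a product
  of $\abs{j-l}$ such matrices.
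\end{proof}

For $0\leq j\leq2n$ define a norm on $\bbR^d$ by
\[
  \norm{z}_{(j)}:=\min_{z=z_0+z_1}
  \Big(\big(2^{j(\theta-1/2)}\norm{z_0}_2\big)^q
  +\big(2^{j(\theta-1/q)}\norm{z_1}_q\big)^q\Big)^{1/q}.
\]
Our norm is
\begin{equation}
  \label{eq:norm}
  \nu(x):=\Big(\sum_{j=0}^{2n}\norm{A_jx}_{(j)}^q\Big)^{1/q}.
\end{equation}

Each space $(\bbR^d,\norm{\cdot}_{(j)})$ is isometric to a quotient of
$\ell_2^d\oplus_q\ell_q^d$. The latter embeds isometrically in $L_q$,
because $\ell_2^d$ does so by means of Gaussian variables. The class of
quotients of subspaces of $L_q$ is closed under finite $\ell_q$-sums
and under taking subspaces. Therefore it contains $(\bbR^d,\nu)$.

All we need to know about $\nu$ is contained in the following lemma.
Its first two parts say that on flat vectors with $2^l$ non-zero
coordinates, $\nu$ behaves like the $\ell_p$-norm twisted by $A_l$.

\begin{lemma}
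  \label{lem:estimates}
  For $x,y\in\bbR^d$ and $0\leq l\leq2n$ we have
  \begin{enumerate}[(a)]
  \item $\nu(x)\leq n\,2^{l\theta}J_l(A_lx)$,
  \item $\nu^*(y)\leq2\cdot2^{l(1-\theta)}J_l(A_l^{-1}y)$,
  \item $\frac12\norm{x}_\infty\leq\nu(x)\leq n^2\norm{x}_p$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (a) Let $z\in\bbR^d$. For $j\geq l$ we use the decomposition $z=z+0$,
  and for $j\leq l$ we use $z=0+z$. By \eqref{eq:holder} this gives
  \[
    \norm{z}_{(j)}\leq
    \begin{cases}
      2^{l\theta}\,2^{-(j-l)(1/2-\theta)}J_l(z)&\text{if } j\geq l,\\
      2^{l\theta}\,2^{-(l-j)(\theta-1/q)}J_l(z)&\text{if } j\leq l.
    \end{cases}
  \]
  Both $1/2-\theta$ and $\theta-1/q$ are at least $\beta$. By
  Lemma~\ref{lem:path}(b) we have
  $J_l(A_jx)\leq2^{\beta\abs{j-l}}J_l(A_lx)$. Hence
  $\norm{A_jx}_{(j)}\leq2^{l\theta}J_l(A_lx)$ for every $j$. It remains
  to note that $(2n+1)^{1/q}\leq n$.

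  (b) Put $w=A_l^{-1}y$, so that $y^\top x=w^\top A_lx$. For every
  decomposition $A_lx=z_0+z_1$, Hölder's inequality and
  \eqref{eq:holder} yield
  \begin{align*}
    \abs{y^\top x}
    &\leq J_l(w)\big(2^{l/2}\norm{z_0}_2+2^{l(1-1/q)}\norm{z_1}_q\big)\\
    &=2^{l(1-\theta)}J_l(w)\big(2^{l(\theta-1/2)}\norm{z_0}_2
      +2^{l(\theta-1/q)}\norm{z_1}_q\big).
  \end{align*}
  For the optimal decomposition the last bracket is at most
  $2\norm{A_lx}_{(l)}\leq2\nu(x)$.

  (c) The first inequality is (b) with $l=0$ and $y=e_b$. For the second
  one let $\norm{x}_p\leq1$, and write $x=\sum_{u<n}2^{-u\theta}x_u$ as
  in Lemma~\ref{lem:dyadic}. By (a) and Lemma~\ref{lem:path}(a) we have
  $\nu(x_u)\leq n2^{u\theta}$.
\end{proof}

\section{Spread Random Vectors}
\label{sec:spread}

We will test operators on random vectors whose independent copies
hardly overlap. For $0\leq u<n$ we call a random vector $x$ in $\bbR^d$
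\emph{$u$-spread} if
\[
  J_u(x)\leq1 \text{ always},\qquad\text{and}\qquad
  \bbE\,x(b)^2\leq\frac1m \text{ for all } b.
\]
Both conditions are convex and invariant under signed permutations.
Hence $Dx$ is $u$-spread whenever $x$ is $u$-spread and $D\in\calD$.

Suppose that $x,y,\dots$ are random vectors on a common probability
space, and let $0\leq\rho<24h$ be an integer. Take $2^\rho$ independent
copies $(x^{(i)},y^{(i)},\dots)$ of the whole tuple. Let $\xi_i$ be
independent uniform signs, independent of these copies, and put
\[
  \Sigma_\rho x:=\sum_{i=1}^{2^\rho}\xi_ix^{(i)},\qquad
  \Sigma_\rho y:=\sum_{i=1}^{2^\rho}\xi_iy^{(i)},\quad\dots
\]
The operation $\Sigma_\rho$ is linear, and for every matrix $S$ it
satisfies $\Sigma_\rho Sx=S\Sigma_\rho x$ and
\begin{equation}
  \label{eq:diagonal}
  \bbE\,(\Sigma_\rho y)^\top S\,\Sigma_\rho x=2^\rho\,\bbE\,y^\top Sx.
\end{equation}
It moves a spread vector from scale $u$ to scale $u+\rho$. Note that
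$u+\rho\leq2n$ by \eqref{eq:conditions}, so Lemma~\ref{lem:estimates}
is available at that scale.

\begin{lemma}
  \label{lem:sums}
  If $x$ is $u$-spread and $0\leq\rho<24h$, then
  $\bbE\,J_{u+\rho}(\Sigma_\rho x)^2\leq n^2$.
\end{lemma}
\begin{proof}
  We always have $\norm{\Sigma_\rho x}_1\leq2^{u+\rho}$. Thus
  $J_{u+\rho}(\Sigma_\rho x)\leq Y:=\max\{1,\norm{\Sigma_\rho x}_\infty\}$.
  Since $\cosh t\leq1+t^2$ for $\abs{t}\leq1$, and $2^\rho\leq m$, every
  coordinate satisfies
  \[
    \bbE\cosh\big((\Sigma_\rho x)(b)\big)
    =\big(\bbE\cosh x(b)\big)^{2^\rho}\leq(1+1/m)^m\leq e.
  \]
  Therefore $\bbE\,e^Y\leq e+2ed\leq3ed$. The function $(\ln t)^2$ is
  concave on $[e,\infty)$, so $\bbE\,Y^2\leq(\ln(3ed))^2\leq n^2$.
\end{proof}

Spread vectors arise from vectors with small coordinates. For
$\delta>0$ we call a random vector $x$ \emph{$\delta$-light} if
\[ \bbE\,x(b)^2\leq\frac{\delta^2}{m\,d^{2\theta}}\qquad\text{for all } b. \]

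\begin{lemma}
  \label{lem:light}
  Let $x$ be a random vector. In both of the following statements, the
  new random vectors are functions of $x$.
  \begin{enumerate}[(a)]
  \item If $x$ is $1$-light and $\norm{x}_p\leq1$ always, then
    $x=\sum_{u=0}^{n-1}2^{-u\theta}x_u$, where $x_u$ is $u$-spread.
  \item If $x$ is $\delta$-light, then there are $v$-spread vectors
    $y_v$, $0\leq v<n$, with
    \[ \bbE\norm{x}_p\leq\delta+\sum_{v=0}^{n-1}2^{-v(1-\theta)}\,\bbE\,y_v^\top x. \]
  \end{enumerate}
\end{lemma}
\begin{proof}
  For (a), apply Lemma~\ref{lem:dyadic} with $r=p$ to each value of $x$.
  We get $\bbE\,x_u(b)^2\leq d^{2\theta}\,\bbE\,x(b)^2\leq1/m$.

  For (b), let $x'$ be the restriction of $x$ to the coordinates with
  $\abs{x(b)}>\delta d^{-\theta}$. Then $\norm{x-x'}_p\leq\delta$. Let
  $r=1/(1-\theta)$ be the exponent conjugate to $p$. Choose $y$,
  supported in the support of $x'$, with $\norm{y}_r\leq1$ and
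  $y^\top x=\norm{x'}_p$. Lemma~\ref{lem:dyadic} gives
  $y=\sum_v2^{-v(1-\theta)}y_v$, where $J_v(y_v)\leq1$ and $y_v$ is again
  supported in the support of $x'$. By Chebyshev's inequality,
  \[ \bbE\,y_v(b)^2\leq\bbP\big(\abs{x(b)}>\delta d^{-\theta}\big)\leq\frac1m. \]
  So $y_v$ is $v$-spread. Now take expectations in
  $\norm{x}_p\leq\delta+y^\top x$.
\end{proof}

\section{Operators Are Almost Multiples of the Identity}
\label{sec:operators}

For $0\leq u,v<n$ and $S\in\bbR^{d\times d}$ define
\[ N_{u,v}(S):=2^{-u\theta-v(1-\theta)}\sup\abs{\bbE\,y^\top Sx}. \]
The supremum runs over all pairs $(x,y)$ on a common probability space
such that $x$ is $u$-spread and $y$ is $v$-spread. We do not require
$x$ and $y$ to be independent. This is a seminorm, and since $\calD$
preserves spread vectors,
\begin{equation}
  \label{eq:module}
  N_{u,v}(DSD')\leq N_{u,v}(S)\qquad\text{for } D,D'\in\calD.
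\end{equation}

The next lemma shows that one and the same test pair sees all the
matrices $A_j$.

\begin{lemma}
  \label{lem:all-scales}
  Let $0\leq u,v<n$, and let $\sigma\equiv v-u \pmod{24h}$. For every
  matrix $T$ and every $j\in\bbZ$ we have
  \[ N_{u,v}\big(A_{j+\sigma}TA_j^{-1}\big)\leq2n^3\nu(T). \]
\end{lemma}
\begin{proof}
  Choose $0\leq\rho<24h$ with $u+\rho\equiv j\pmod{24h}$. Then
  $A_j=A_{u+\rho}$ and $A_{j+\sigma}=A_{v+\rho}$. Let $x$ be $u$-spread
  and let $y$ be $v$-spread. By Lemma~\ref{lem:estimates},
  \begin{align*}
    \nu\big(A_j^{-1}\Sigma_\rho x\big)
    &\leq n\,2^{(u+\rho)\theta}J_{u+\rho}(\Sigma_\rho x),\\
    \nu^*\big(A_{j+\sigma}\Sigma_\rho y\big)
    &\leq2\cdot2^{(v+\rho)(1-\theta)}J_{v+\rho}(\Sigma_\rho y).
  \end{align*}
  We combine this with \eqref{eq:diagonal}, the Cauchy--Schwarz
  inequality and Lemma~\ref{lem:sums}, and obtain
  \begin{align*}
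    2^\rho\,\abs{\bbE\,y^\top A_{j+\sigma}TA_j^{-1}x}
    &=\abs{\bbE\,(A_{j+\sigma}\Sigma_\rho y)^\top T\,(A_j^{-1}\Sigma_\rho x)}\\
    &\leq2n^3\,\nu(T)\,2^\rho\,2^{u\theta+v(1-\theta)}.\qedhere
  \end{align*}
\end{proof}

\begin{proposition}
  \label{prop:seminorm}
  For every matrix $T$ and all $0\leq u,v<n$ we have
  \[ N_{u,v}\Big(T-\frac{\tr T}{d}\,I\Big)\leq\frac{88n^4}{K}\,\nu(T). \]
\end{proposition}
\begin{proof}
  Write $N=N_{u,v}$ and $B=2n^3\nu(T)$. Choose
  $\sigma\equiv v-u\pmod{24h}$ with $\abs{\sigma}\leq12h$. We claim that
  \begin{equation}
    \label{eq:commutator}
    N(UT-TU)\leq\frac{4B}{K}\qquad\text{for } U\in\{U_1,\dots,U_5\}.
  \end{equation}

  Assume first that $\abs{\sigma}\leq h$. Let $1\leq i\leq10$ and take
  $j=c_i$. Then $A_j^{-1}\Pi_i=K\Pi_i$ and
  $(I-\Pi_i)A_{j+\sigma}=I-\Pi_i$. Hence
  \[
    (I-\Pi_i)T\Pi_i=K^{-1}(I-\Pi_i)\big(A_{j+\sigma}TA_j^{-1}\big)\Pi_i.
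  \]
  By \eqref{eq:module} and Lemma~\ref{lem:all-scales}, this matrix has
  seminorm at most $B/K$. For $\Pi=\frac12(I+U)$, both $\Pi$ and $I-\Pi$
  occur among $\Pi_1,\dots,\Pi_{10}$, and
  \[ UT-TU=2\Pi T(I-\Pi)-2(I-\Pi)T\Pi. \]
  This proves \eqref{eq:commutator} in the first case.

  Now assume that $\abs{\sigma}>h$, and take $j=22h$. Then
  $A_j^{-1}=K^2I$, so
  \[
    T=K^{-1}\big(K^{-1}A_{j+\sigma}^{-1}\big)\big(A_{j+\sigma}TA_j^{-1}\big).
  \]
  The first bracket lies in $\calD$ by Lemma~\ref{lem:path}(c). Hence
  $N(T)\leq B/K$, and \eqref{eq:commutator} follows from
  \eqref{eq:module}.

  Let $W=V_1\cdots V_L$ be a product of $L\leq11n$ of the five
  involutions. Then
  \[
    WTW^{-1}-T=\sum_{i=1}^LV_1\cdots V_{i-1}\,(V_iT-TV_i)\,V_iV_{i-1}\cdots V_1.
  \]
  By \eqref{eq:module} and \eqref{eq:commutator} this has seminorm at
  most $44nB/K$. Averaging over the random matrix $W$ from
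  Lemma~\ref{lem:involutions} finishes the proof.
\end{proof}

It remains to find test vectors inside a given subspace, and to pass
from the seminorms back to $\nu$.

\begin{proposition}
  \label{prop:almost-scalar}
  Let $T\in\bbR^{d\times d}$ and $\lambda=(\tr T)/d$. Every subspace
  $E\subseteq\bbR^d$ with
  \[ \dim E\geq16n^4K^2m\,d^{2\theta} \]
  contains a vector $z\neq0$ with
  $\nu(Tz-\lambda z)\leq n^{14}K^{-1}\nu(T)\nu(z)$.
\end{proposition}
\begin{proof}
  We may assume $\nu(T)=1$. Put $S=T-\lambda I$. All eigenvalues of $T$
  have modulus at most one, so $\abs{\lambda}\leq1$ and $\nu(S)\leq2$.
  The claim is therefore trivial if $K<4$, and we assume $K\geq4$.

  \emph{Step 1: a light vector in $E$.} Equip $E$ with the norm
  \[ \norm{x}_\sharp:=\max\Big\{\norm{x}_\infty,\frac{\norm{Sx}_\infty}{4n^2}\Big\}. \]
  By Lemma~\ref{lem:estimates}(c) we have
  $\norm{Sx}_\infty\leq2\nu(Sx)\leq4n^2\norm{x}_p$, and so
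  $\norm{x}_\sharp\leq\norm{x}_p$. Take the random vector provided by
  Lemma~\ref{lem:john} for this norm, and divide it by its
  $\ell_p$-norm, which is at least one. We obtain a random vector
  $x\in E$ with $\norm{x}_p=1$ and
  \[
    \bbE\,x(b)^2\leq\frac{1}{\dim E},\qquad
    \bbE\,(Sx)(b)^2\leq\frac{16n^4}{\dim E}\qquad\text{for all } b.
  \]
  By the assumption on $\dim E$, both $x$ and $Sx$ are $K^{-1}$-light.

  \emph{Step 2: $Sx$ is small in $\ell_p$.} Apply
  Lemma~\ref{lem:light}(a) to $x$ and Lemma~\ref{lem:light}(b) to $Sx$.
  Together with Proposition~\ref{prop:seminorm} this gives
  \[
    \bbE\norm{Sx}_p
    \leq\frac1K+\sum_{u,v=0}^{n-1}2^{-u\theta-v(1-\theta)}\,\bbE\,y_v^\top Sx_u
    \leq\frac{89n^6}{K}=:\gamma.
  \]
  Let $x'=x$ on the event $\{\norm{Sx}_p\leq2\gamma\}$, and let $x'=0$
  otherwise. By Markov's inequality, $\bbE\norm{x'}_p\geq1/2$. The
  vectors $x'$ and $Sx'$ are still $K^{-1}$-light.

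  \emph{Step 3: moving to an untwisted scale.} Since $x'$ is
  $\frac14$-light, Lemma~\ref{lem:light}(b) yields an index $v$ and a
  $v$-spread vector $y$ with
  \[ \bbE\,y^\top x'\geq\frac{2^{v(1-\theta)}}{4n}. \]
  Choose $0\leq\rho<24h$ with $v+\rho\equiv0\pmod{24h}$, so that
  $A_{v+\rho}=I$. Let $z:=\Sigma_\rho x'$, a random vector in $E$. By
  \eqref{eq:diagonal}, Lemma~\ref{lem:estimates}(b) and
  Lemma~\ref{lem:sums},
  \[
    \frac{2^\rho\,2^{v(1-\theta)}}{4n}\leq\bbE\,(\Sigma_\rho y)^\top z
    \leq2n\,2^{(v+\rho)(1-\theta)}\big(\bbE\,\nu(z)^2\big)^{1/2}.
  \]
  That is,
  \begin{equation}
    \label{eq:z-large}
    \big(\bbE\,\nu(z)^2\big)^{1/2}\geq\frac{2^{\rho\theta}}{8n^2}.
  \end{equation}

  On the other hand, $w:=Sx'/(2\gamma)$ satisfies $\norm{w}_p\leq1$, and
  it is $1$-light because $2\gamma K\geq1$. Write
  $w=\sum_u2^{-u\theta}w_u$ as in Lemma~\ref{lem:light}(a). By
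  Lemma~\ref{lem:estimates}(a) and Lemma~\ref{lem:path}(a),
  \[ \nu(\Sigma_\rho w_u)\leq n\,2^{(u+\rho)\theta}J_{u+\rho}(\Sigma_\rho w_u). \]
  As $Sz=2\gamma\,\Sigma_\rho w$, Lemma~\ref{lem:sums} and Minkowski's
  inequality give
  \begin{equation}
    \label{eq:Sz-small}
    \big(\bbE\,\nu(Sz)^2\big)^{1/2}\leq2\gamma n^3\,2^{\rho\theta}.
  \end{equation}
  By \eqref{eq:z-large} and \eqref{eq:Sz-small}, some non-zero value of
  $z$ satisfies $\nu(Sz)\leq16\gamma n^5\nu(z)$. Finally,
  $16\gamma n^5=1424\,n^{11}/K\leq n^{14}/K$, since $n\geq24$.
\end{proof}

We can now choose the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:operators}]
  We begin with (a). If $d^{\eps^2/400}\leq n^{14}$, the claim holds for
  the Euclidean norm with $\lambda=0$. So assume that
  $d^{\eps^2/400}>n^{14}$, and put
  \[ \beta:=\frac{\eps}{8},\qquad h:=\Big\lfloor\frac{\eps\log_2d}{50}\Big\rfloor. \]
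  Our assumption implies $\eps^2\log_2d>5600$, so $h\geq1$. The
  conditions \eqref{eq:conditions} follow from $\eps\leq1-2/q$. We have
  \[
    K\geq\tfrac12\,d^{\eps^2/400},\qquad
    K^2m\leq2^{25h}\leq d^{\eps/2},\qquad
    d^{2\theta}=d^{2/q+\eps/4}.
  \]
  Since also $18n^4\leq n^{14}\leq d^{\eps/4}$, it follows that
  \begin{equation}
    \label{eq:dimension}
    16n^4K^2m\,d^{2\theta}+2\leq d^{2/q+\eps}.
  \end{equation}
  If $d$ is odd, Proposition~\ref{prop:almost-scalar} now proves (a)
  for the norm \eqref{eq:norm}.

  If $d$ is even, then $\lceil\log_2(d-1)\rceil=n$. Let $X$ be the space
  of dimension $d-1$ constructed with the same $q$, $\beta$ and $h$, and
  let $\nu$ be the norm of $X\oplus_q\bbR$. This space is again a
  quotient of a subspace of $L_q$. Given an operator $T$ on it, let
  $T_0$ be its compression to $X$, whose norm is at most $\nu(T)$. For a
  subspace $E$, the subspace $E_0=\{x\in E\cap X\setsep Tx\in X\}$ has
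  dimension at least $\dim E-2$, and $T=T_0$ on $E_0$. By
  \eqref{eq:dimension} we may apply
  Proposition~\ref{prop:almost-scalar} to $T_0$ and $E_0$. This proves
  (a), with $\lambda=(\tr T_0)/(d-1)$.

  For (b), put $\delta=2n^{14}d^{-\eps^2/400}$. Apply (a) to $T=P$, once
  with the kernel and once with the range of $P$ as the subspace. We get
  $\abs{\lambda}\leq\delta\nu(P)$ and
  $\abs{1-\lambda}\leq\delta\nu(P)$ for the same $\lambda$. Hence
  $\nu(P)\geq1/(2\delta)$.
\end{proof}

\section{Projections of Small Norm in Arbitrary Spaces}
\label{sec:upper}

In this section $\nu$ is an arbitrary norm on $\bbR^d$. We follow the
dichotomy of \cite{ST09}: either there is a well-complemented Euclidean
subspace, or the space or its dual contains a good copy of
$\ell_\infty^k$. We rely on the following known results. In them, $g$
is a standard Gaussian vector in $\bbR^d$ and the $\xi_i$ are
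independent uniform signs.

\begin{enumerate}[(F1)]
\item (\name{Figiel}, \name{Tomczak-Jaegermann} and \name{Pisier}, see
  \cite{FT79,Pis89}.) After a linear change of coordinates,
  $\bbE\nu(g)\cdot\bbE\nu^*(g)\leq C_0\,d\,n$, where $C_0$ is an
  absolute constant.
\item (\name{Chevet} and \name{Gordon}, see \cite{Gor85,DS01}.) Let
  $H\subseteq\bbR^d$ be a subspace. Let $G$ be a $d\times k$ matrix
  whose columns are independent standard Gaussian vectors in $H$, where
  $k\leq\dim H$. Then
  \[
    \bbE\norm{G\colon\ell_2^k\to(\bbR^d,\nu)}
    \leq\bbE\nu(g)+\sqrt{k}\max\{\nu(x)\setsep x\in H,\ \norm{x}_2=1\}.
  \]
  With probability at least $1-e^{-2}$, the smallest singular value of
  $G$ is at least $\sqrt{\dim H}-\sqrt{k}-2$.
\item (\name{Alon} and \name{Milman} \cite{AM83}, in the form due to
  \name{Talagrand} \cite{Tal95}; see also \cite[Section~4]{ST09}.) Let
  $z_1,\dots,z_s$ be vectors with $\nu(z_i)\geq1$. Put
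  $\mu=\bbE\nu(\sum_i\xi_iz_i)$ and $w=\max_\pm\nu(\sum_i\pm z_i)$.
  There are index sets $\tau$ and $\tau'$ with
  $\abs{\tau}\geq s\mu/(2w)$ and $\abs{\tau'}\geq s/(8w)$ such that, for
  all scalars $t_i$,
  \[
    \nu\Big(\sum_{i\in\tau}t_iz_i\Big)\leq4\mu\max_{i\in\tau}\abs{t_i},
    \qquad
    \nu\Big(\sum_{i\in\tau'}t_iz_i\Big)\geq\frac12\max_{i\in\tau'}\abs{t_i}.
  \]
\end{enumerate}

We also need the blocking argument of \name{James} \cite{Jam64}. Call a
finite family of vectors \emph{$w$-bounded} if each of them has norm at
least one and all their signed sums have norm at most $w$. By
convexity, subfamilies of a $w$-bounded family are $w$-bounded.

\begin{lemma}
  \label{lem:james}
  Let $r,j\geq1$ be integers and $w\geq1$. If a normed space contains a
  $w^j$-bounded family of $r^j$ vectors, then it contains a $w$-bounded
  family of $r$ vectors.
\end{lemma}
\begin{proof}
  Split the family into groups of size $r$. If no group is $w$-bounded,
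  then each group has a signed sum of norm greater than $w$. These sums,
  divided by $w$, form a $w^{j-1}$-bounded family of $r^{j-1}$ vectors.
  The claim follows by induction on $j$.
\end{proof}

\begin{proposition}
  \label{prop:upper}
  There is an absolute constant $C$ such that
  $s_k(\nu)\leq Cn\,d^{32\alpha^2}$ for every norm $\nu$ on $\bbR^d$ and
  every integer $2\leq k=d^\alpha\leq d/2$.
\end{proposition}
\begin{proof}
  If $\alpha>1/32$, the Kadec--Snobar bound gives
  $s_k(\nu)\leq d^{\alpha/2}\leq d^{16\alpha^2}$. So let
  $\alpha\leq1/32$, which implies $d\geq2^{32}$. The constant $s_k(\nu)$
  is invariant under linear changes of coordinates. We may therefore
  assume that $\ell:=\bbE\nu(g)$ and $\ell^*:=\bbE\nu^*(g)$ satisfy
  $\ell\ell^*\leq C_0dn$.

  Suppose first that there are subspaces $F$ and $F'$ of dimension
  greater than $3d/4$ such that
  \[
    \nu(x)\leq\frac{\ell}{\sqrt k}\norm{x}_2\ \text{ on } F,\qquad
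    \nu^*(x)\leq\frac{\ell^*}{\sqrt k}\norm{x}_2\ \text{ on } F'.
  \]
  Then $H=F\cap F'$ has dimension greater than $d/2$. Let $G$ be as in
  (F2). By Markov's inequality, each of the bounds
  \[
    \norm{G\colon\ell_2^k\to(\bbR^d,\nu)}\leq8\ell,\qquad
    \norm{G\colon\ell_2^k\to(\bbR^d,\nu^*)}\leq8\ell^*
  \]
  fails with probability at most $1/4$. Hence there is a matrix $G$ which
  satisfies both of them and whose smallest singular value is at least
  $\sqrt{d/2}-\sqrt{k}-2\geq\sqrt{d}/2$. The projection
  $P=G(G^\top G)^{-1}G^\top$ has rank $k$, and
  \[ \nu(P)\leq8\ell\cdot\frac4d\cdot8\ell^*\leq256\,C_0\,n. \]

  Suppose now that $F$ or $F'$ does not exist. Transposition shows that
  $s_k(\nu)=s_k(\nu^*)$, so we may assume that $F$ does not exist. We can
  then successively choose $s=\lceil d/4\rceil$ orthonormal vectors $x_i$
  with $\nu(x_i)>\ell/\sqrt{k}$. Put $z_i=\sqrt{k}\,x_i/\ell$, and let
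  $\mu$ and $w$ be as in (F3). Comparing signs with Gaussian variables
  gives $\mu\leq\sqrt{\pi k/2}$. For every $y$ with $\nu^*(y)\leq1$,
  Khintchine's inequality gives
  \[
    \sum_i\abs{y^\top z_i}\leq\sqrt{s}\,\Big(\sum_i(y^\top z_i)^2\Big)^{1/2}
    \leq\sqrt{3s}\,\mu,
  \]
  so $w\leq\sqrt{3s}\,\mu$. The first part of (F3) thus provides a
  $6\sqrt{k}$-bounded family of at least $\sqrt{d}/7\geq d^{1/4}$
  vectors.

  Let $r=k^8$ and $j=\lfloor1/(32\alpha)\rfloor$. Then $r^j\leq d^{1/4}$
  and $j\geq1/(64\alpha)$. By Lemma~\ref{lem:james} there is a
  $w'$-bounded family of $r$ vectors, where
  \[
    w':=(6\sqrt{k})^{1/j}\leq\min\{6\sqrt{k},\,36\,k^{32\alpha}\}.
  \]
  Since $r/(8w')\geq k$, the second part of (F3) selects from this family
  $k$ vectors $z'_1,\dots,z'_k$ such that
  \[
    \tfrac12\max_i\abs{t_i}\leq\nu\Big(\sum_{i=1}^kt_iz'_i\Big)\leq w'\max_i\abs{t_i}
  \]
  for all scalars $t_i$. By the Hahn--Banach theorem, the coordinate
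  functionals of this basis extend to functionals $f_i$ on $\bbR^d$ of
  norm at most $2$. Then $Px=\sum_if_i(x)z'_i$ is a projection of rank
  $k$ with $\nu(P)\leq2w'\leq72\,d^{32\alpha^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  The upper bound is Proposition~\ref{prop:upper}. For the lower bound,
  apply Theorem~\ref{thm:operators}(b) with $q=4/\alpha$ and
  $\eps=\alpha/2$. Then $d^{2/q+\eps}=k$, so every projection of rank
  between $k$ and $d-k$ has norm at least
  $d^{\alpha^2/1600}/(4n^{14})$.
\end{proof}

\end{document}
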